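\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\V}{\mathcal V}
\newcommand{\N}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\setlist[enumerate]{label=(\alph*)}

\title{Nucleation and growth for the Ising model on every Bravais lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the ferromagnetic Ising model on $\Z^d$ with arbitrary translation invariant couplings of finite range, evolving in infinite volume under Metropolis dynamics. For every small positive field outside a countable set, we determine the exponential rate of the relaxation time of the minus phase as the temperature vanishes. The rate solves a recursion over the subspaces spanned by interaction vectors, in which each step selects a basis of slowest growing facets. This extends the theorems of Dehghanpour--Schonmann and Cerf--Manzo, which concern the isotropic nearest neighbor model, to anisotropic couplings, to any finite range, and to the triangular, face centered and body centered cubic lattices. The proof does not need the shape of the critical droplets.
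\end{abstract}

\maketitle

\section{Introduction}

A magnet prepared in the minus phase and placed in a weak positive field can stay in that phase for a very long time. It leaves it when a fluctuation produces a droplet of the plus phase that is large enough to grow. The basic problem of metastability is to compute this time from the microscopic interaction.

In a fixed finite volume and at vanishing temperature, the pathwise approach \cite{MNOS,OV} and the potential theoretic approach \cite{BdH} reduce the problem to the study of an energy landscape. That study has been carried out one lattice at a time: for the square and cubic lattices in \cite{NS,BAC,N}, for anisotropic and next nearest neighbor couplings in \cite{KO1,KO2}, and for the hexagonal lattice by Apollonio, Jacquier, Nardi and Troiani \cite{AJNT}; see \cite{J} for a survey. The last of these papers is our starting point. It shows how strongly the critical droplets depend on the lattice, and it obtains them from an exact solution of a discrete isoperimetric problem. One is led to ask what can be said for a lattice on which no such solution is available.

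We address this question in infinite volume. There the origin is invaded by a droplet that was born far away, so the speed of growth matters as much as the nucleation rate. For the isotropic nearest neighbor model, Dehghanpour and Schonmann \cite{DS} on $\Z^2$, and Cerf and Manzo \cite{CM} on $\Z^d$, proved that the relaxation time is $e^{\beta(\kappa+o(1))}$ with
\begin{equation}\label{eq:CM}
\kappa=\frac{\Gamma_1+\dots+\Gamma_d}{d+1},
\end{equation}
where $\Gamma_k$ is the energy of the $k$-dimensional critical droplet. We know of no published extension to other couplings. The proof in \cite{CM} uses the nested family of exact isoperimetric minimizers of $\Z^d$, and for general interactions such a family need not exist \cite{StSw}. A different regime, with fixed temperature and vanishing field, is studied in \cite{S,SS}.

In this paper we find the relaxation exponent for every translation invariant ferromagnet of finite range, in every dimension. Formula \eqref{eq:CM} is replaced by the recursion \eqref{eq:kappa}. Different facets of a droplet now move at exponentially different speeds, and the recursion selects the slowest linearly independent ones.

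The induction on the faces of a droplet, and the comparison with independent slabs, come from \cite{DS,CC,CM}. We also use restricted ensembles as in \cite{S}, the merging procedure of \cite{AL}, the comparison of ordered processes through their one point functions as in \cite{MO}, and the uncrossing argument of \cite{BS}. Growth is described by polytopes, as is usual for monotone cellular automata \cite{BSU}. Three further ingredients replace the exact knowledge of the landscape.
\begin{itemize}
\item A subcritical droplet can be translated at a small cost, and this implies that it is never a deep trap. No bound on the depth of such traps was available in \cite{CM}.
\item Submodularity of the energy yields a restricted ensemble whose exit rate has the exact exponent in any volume.
\item Tubes with a zonotope as cross section and plus spins outside form a class of metastable systems that is closed under the induction.
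\end{itemize}

We do not compute the prefactor, and we leave out a countable set of fields. Lattices with several sites per cell are not covered. This excludes the hexagonal lattice, though not its triangular dual.

Section~\ref{sec:model} contains the model and the main results. Section~\ref{sec:geom} states the geometric facts that we need, and Section~\ref{sec:land} studies the energy landscape. The lower and upper bounds on the relaxation time are proved in Sections~\ref{sec:lower} and~\ref{sec:upper}. The geometric lemmas are proved in Section~\ref{sec:zono}.

\section{Model description and main results}\label{sec:model}

\subsection{Ising model on a Bravais lattice}
Fix $d\ge1$, a finite set $\V=-\V\subset\Z^d\setminus\{0\}$ that generates the group $\Z^d$, and couplings $J_v=J_{-v}>0$ for $v\in\V$. After a linear change of coordinates, every connected translation invariant ferromagnet of finite range on a Bravais lattice has this form. Two sites are \emph{neighbors} if their difference is in $\V$. We put $r_0=\max_{v\in\V}|v|$ and write $\B(x,r)$ for the Euclidean ball. For $h>0$ the formal Hamiltonian is
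\[
H(\sigma)=-\frac12\sum_{\{x,y\}:\,y-x\in\V}J_{y-x}\,\sigma(x)\sigma(y)-\frac h2\sum_x\sigma(x).
\]
We identify a configuration with its set of plus sites, so that $\underline{-1}=\emptyset$. In the Metropolis dynamics each spin flips at rate $\exp(-\beta[\Delta H]_+)$, where $\Delta H$ is the resulting change of energy. Let $(\sigma_t)_{t\ge0}$ be the process on $\Z^d$ started from $\underline{-1}$.

All processes are built from the same randomness. Each site has an up-clock and a down-clock, which are Poisson processes of rate one with uniform marks. When a clock rings, the corresponding flip is made if the mark is below its rate. This coupling is monotone in the initial configuration and in any spins that are kept frozen.

A function of $\beta$ is \emph{SES} if it is $o(e^{-M\beta})$ for every $M$. We use the standard \emph{finite speed of propagation} \cite{S}. There is $c_0$ such that, for each $C$, the following holds outside an event of SES probability, for all sites and times bounded by $e^{C\beta}$ and all $t\ge\beta^2$. The spin at $x$ during $[s,s+t]$ is determined by the clocks in $\B(x,c_0t)$ and by the configuration in this ball at time $s$.

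\subsection{Metastability: definitions and notation}
A \emph{path} is a finite sequence of configurations that differ by one site at each step. It is \emph{increasing} if it only adds sites. The \emph{communication height} $\Phi(\sigma,\sigma')$ is the least value of $\max H$ over paths from $\sigma$ to $\sigma'$. The \emph{stability level} $V_\sigma$ is the least value of $\Phi(\sigma,\sigma')-H(\sigma)$ over $\sigma'$ with $H(\sigma')<H(\sigma)$, and is infinite if there is no such $\sigma'$. We use three facts about a Metropolis chain $X$ on a fixed finite connected state space.
\begin{enumerate}[label=(F\arabic*)]
\item For $V\ge0$ and $\eps>0$, the probability of not visiting $\{\sigma:V_\sigma>V\}$ before time $e^{\beta(V+\eps)}$ is SES, uniformly in the starting point \cite[Theorem 3.1]{MNOS}.
\item By reversibility, $\Pp_\sigma(X_t=\sigma')\le e^{-\beta(H(\sigma')-H(\sigma))}$. The probability of visiting $\sigma'$ before time $t$ is at most $C(1+t)$ times this bound.
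\item While the chain is at $\sigma$, excursions that reach $\sigma'$ before returning start at rate at least $ce^{-\beta(\Phi(\sigma,\sigma')-H(\sigma))}$. This is the lower bound on the capacity given by one optimal path \cite{BdH}.
\end{enumerate}
If $\eps$ is small, then (F1) and (F2) give
\begin{equation}\label{eq:fixedtime}
\Pp(V_{X_t}>V)\to1\qquad\text{for }t=e^{\beta(V+\eps)}.
\end{equation}
Indeed, choose $\eps$ so that no stability level lies in $(V,V+2\eps]$. After visiting $\sigma$ with $V_\sigma>V$, the chain stays below $H(\sigma)+V+2\eps$ up to time $t$, and at time $t$ it has energy $H(\sigma)$, with probability tending to one. Its state then has stability level at least $V_\sigma$.

\begin{definition}
A \emph{flat} is a subspace $F\subset\R^d$ spanned by a subset of $\V$. We write $\V_F=\V\cap F$ and let $\Lambda_F$ be the group generated by $\V_F$. An \emph{$F$-sheet} is a coset of $\Lambda_F$ in $\Z^d$. For a finite subset $A$ of a sheet, put
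\[
P_F(A)=\sum_{x\in A}\sum_{v\in\V_F}J_v\mathbf 1_{\{x+v\notin A\}},\qquad H_F(A)=P_F(A)-h|A|.
\]
The \emph{energy barrier} $\Gamma(F)=\Gamma(F,h)$ is the infimum of $\max H_F$ over paths in $\Lambda_F$ from $\emptyset$ to a set of negative energy.
\end{definition}

Thus $H_F$ is the Ising energy that keeps only the bonds parallel to $F$. It is submodular:
\begin{equation}\label{eq:sub}
H_F(A\cup B)+H_F(A\cap B)\le H_F(A)+H_F(B).
\end{equation}
If $\gamma$ is a path and $S$ is a set, then $\gamma\cap S$ and $\gamma\cup S$ are paths once repetitions are deleted.

\begin{definition}
Put $\kappa(\{0\})=0$. For a flat of dimension $k\ge1$, put
\begin{equation}\label{eq:kappa}
\kappa(F)=\frac1{k+1}\Big(\Gamma(F)+\max\sum_{i=1}^k\kappa(F_i)\Big),
\end{equation}
where the maximum is over flats $F_1,\dots,F_k\subset F$ of dimension $k-1$ with $F_1\cap\dots\cap F_k=\{0\}$. We write $\kappa(h)=\kappa(\R^d)$.
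\end{definition}

The barriers, and hence $\kappa(h)$, are nonincreasing in $h$. So $\kappa(h)$ equals its right limit $\kappa(h+)$ outside a countable set.

\subsection{Main results}

\begin{theorem}[Relaxation time]\label{thm:main}
There is $h_0>0$, depending only on the couplings, such that for every $h\in(0,h_0)$ and every local function $f$,
\[
\lim_{\beta\to\infty}\mathbb E\,f(\sigma_{e^{\beta a}})=
\begin{cases}
f(\underline{-1})&\text{if }a<\kappa(h+),\\
f(\underline{+1})&\text{if }a>\kappa(h).
\end{cases}
\]
In particular, for all but countably many $h\in(0,h_0)$ the relaxation time is $e^{\beta(\kappa(h)+o(1))}$.
\end{theorem}

The recursion has a simple meaning. A new layer on a facet parallel to $F_i$ is an Ising model with energy $H_{F_i}$, so this facet moves at speed $e^{-\beta\kappa(F_i)}$. At time $t$ a droplet has volume of order $\prod_i te^{-\beta\kappa(F_i)}$, where the product is over the slowest independent facets. Relaxation occurs when this volume, multiplied by $te^{-\beta\Gamma(F)}$, is of order one.

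For the isotropic nearest neighbor model, \eqref{eq:kappa} reduces to \eqref{eq:CM}. The barriers are then continuous in $h$ \cite{CM}, so Theorem~\ref{thm:main} contains the infinite volume theorem of \cite{CM}.

The size of the barriers is governed by the zonotope $K_F=\sum_{v\in\V_F}[0,J_vv]$. Let $|K_F|$ be its volume, normalized so that $\Lambda_F$ has covolume one.

\begin{proposition}[Size of the barriers]\label{prop:barrier}
If $\dim F=k\ge1$, then $\Gamma(F)=(1+o(1))G(F)$ as $h\to0$, where
\[
G(F)=|K_F|\Big(\frac{k-1}h\Big)^{k-1}\qquad(0^0=1).
\]
\end{proposition}

\begin{corollary}[Examples]\label{cor:ex}
Let $h$ be small and $\Gamma=\Gamma(\R^d)$. Let $\Gamma_{\rm sq}$ and $\Gamma_{\rm tri}$ be the barriers of the square and triangular lattices with nearest neighbor coupling $J$.
\begin{enumerate}
\item For nearest neighbor couplings $J_1,\dots,J_d$ on $\Z^d$,
\[
\kappa=\frac1{d+1}\sum_{j=1}^d\binom dj^{-1}\sum_{I\subset\{1,\dots,d\},\,|I|=j}\Gamma(\R^I).
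\]
\item On the triangular lattice, $\kappa=(\Gamma+2J-h)/3$. On the square lattice with axial coupling $J_1$ and diagonal coupling $J_2$, $\kappa=(\Gamma+2\max(J_1,J_2)-h)/3$.
\item On the face centered cubic lattice, $\kappa=(\Gamma+\Gamma_{\rm tri}+2J-h)/4$. On the body centered cubic lattice, $\kappa=(\Gamma+\Gamma_{\rm sq}+2J-h)/4$.
\end{enumerate}
\end{corollary}

Throughout, $\delta>0$ is a small constant depending only on $d$, and $O(\delta)$ is bounded by $\delta$ times a dimensional constant. The field is small in terms of $\delta$ and the couplings. Constants $c,C$ never depend on $\beta$. In Sections~\ref{sec:geom}, \ref{sec:land} and~\ref{sec:zono} they do not depend on $h$ either.

\section{Geometry of the model}\label{sec:geom}

Let $F$ be a flat of dimension $k\ge1$. Let $\N_F$ be the finite set of linear forms $n$ on $F$ such that $F_n=\ker n$ is a flat of dimension $k-1$ and $n(\Lambda_F)=\Z$. We extend them to $\R^d$ through the orthogonal projection onto $F$. These are the facet normals of the zonotope, so that
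\[
K_F=\{x\in F:n(x)\le b_n\text{ for all }n\in\N_F\},\qquad b_n=\max_{K_F}n .
\]
The maximum in \eqref{eq:kappa} is over bases $n_1,\dots,n_k$ contained in $\N_F$, with $F_i=F_{n_i}$. We write $K=K_{\R^d}$.

\begin{definition}
An \emph{$R$-block} with center $z$ is the set of sites of an $F$-sheet in $z+RK_F$. The polytope $\{x\in z+F:n(x-z)\le a_n\text{ for all }n\in\N_F\}$ is \emph{$R$-round} if $|a_n-Rb_n|\le\eta R$ for all $n$. An \emph{$F$-tube of width $R$} is a set $z+F+RK$.
\end{definition}

Here $z$ need not be a site, and $\eta$ is the constant of the next lemma. We use the same names for the sites of a sheet in a round polytope and for the sites of $\Z^d$ in a tube. The only $\R^d$-tube is the whole space.

\begin{lemma}\label{lem:geom}
If $\eta>0$ is small enough, the following hold.
\begin{enumerate}
\item If $Y$ is $R$-round and $y\in Y$, there is a linear form $\ell$, nonzero on $\V_F$, such that
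\[
x+\sum_{v\in\V_F:\,\ell(v)<0}[0,2\eta RJ_vv]\subset Y\qquad\text{for all }x\in Y\cap\B(y,\eta R).
\]
The left side is a translate of $\eta RK_F$.
\item If $Y$ is an $F$-tube of width $R$, the same inclusion holds with the sum over $v\in\V$, for a form $\ell$ that vanishes on $F$ and is nonzero on $\V\setminus F$.
\item Let $R'<R$ be powers of two, $U$ an $F$-tube of width $R$, and $y\in U$. Then $U\cap\B(y,\eta R')\subset z'+R'K\subset U$ for some $z'$.
\end{enumerate}
\end{lemma}

For $z\in F$, order the sites $x\in\Lambda_F$ by the gauge of $x-z$ with respect to $K_F$, breaking ties by a generic linear form. The first $i$ sites form the set $W_i(z)$. This is our \emph{reference path}, and it passes through every block with center $z$. For $k\ge2$ put
\[
\varphi(s)=k|K_F|^{1/k}s^{1-1/k}-hs,\qquad N=\big\lfloor|K_F|((k-1)/h)^k\big\rfloor .
\]
The function $\varphi$ is concave, its maximum is $G=G(F)$, and the maximum is attained in $[N,N+1)$.

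\begin{lemma}\label{lem:iso}
Let $k\ge2$ and $h\to0$.
\begin{enumerate}
\item For any fixed $C$, uniformly in $z$ and in $|A|,i\le Ch^{-k}$, we have $H_F(A)\ge\varphi(|A|)-o(G)$ and $H_F(W_i(z))\le\varphi(i)+o(G)$.
\item If $0<|A|\le N$, then $c|A|^{1-1/k}\le P_F(A)\le2kH_F(A)$.
\item If $|A|=N$ and $H_F(A)\le(1+o(1))G$, then $|A\cap W_N(z)|\ge(1-o(1))N$ for some $z$.
\end{enumerate}
\end{lemma}

For equal couplings, asymptotic isoperimetry and its stability are due to \cite{BE,BEKR}. We include a proof for general couplings.

\begin{lemma}\label{lem:transl}
Let $k\ge2$, let $A\subset\Lambda_F$ be finite, and let $e\in\V_F$. There is a path from $A$ to $A+e$, through sets between $A\cap(A+e)$ and $A\cup(A+e)$, along which $P_F\le P_F(A)+CP_F(A)^{1-1/(2k)}$.
\end{lemma}

\section{Traps and supercritical droplets}\label{sec:land}

In this section we work in one sheet of a flat $F$ of dimension $k\ge1$. We drop $F$ from $H_F$, $P_F$, $\Gamma(F)$ and $G(F)$, and connectedness refers to $\V_F$. Let $Z(z)$ be the $(C_1/h)$-block with center $z$, where $C_1$ is a large constant.

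\subsection{Absence of deep traps}

\begin{proposition}\label{prop:land}
For small $h$ there are an integer $N$ and, for each $z$, an increasing family of sets, called \emph{ripe at $z$}, with the following properties.
\begin{enumerate}
\item If $0<|A|\le N$ then $H(A)>0$. If $|A|=N$ then $H(A)\ge(1-\delta)G$.
\item If $0<|A|<N$ and $H(A)<(1-2\delta)G$, there is a path through subsets of $A$, from $A$ to a set of lower energy, along which $H\le H(A)+\delta G/2$.
\item If $|A|=N$ and $H(A)\le\Gamma+h$, then $A$ is ripe at some point. The set $Z(z')$ is ripe at $z$ whenever $|z-z'|\le1$.
\item If $A$ is finite and ripe at $z$, there is an increasing path from $A$ to $A\cup Z(z)$ along which $H\le H(A)+\delta G/2$.
\item For every finite $A$ we have $H(A\cup Z(z))\le H(A)-\frac h2|Z(z)\setminus A|$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Propositions~\ref{prop:land} and~\ref{prop:barrier}]
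We begin with (e). The perimeter of a set is $\sum_vJ_v$ times the number of its maximal runs along the lines $x+\Z v$. Each such line that meets $Z=Z(z)$ does so in one run of at least $C_1\min_vJ_v/h$ sites. Hence $P(Z)-P(A\cap Z)\le\frac h2|Z\setminus A|$ if $C_1$ is large, and (e) follows from \eqref{eq:sub}.

\emph{Case $k\ge2$.} Take $N$ as in Section~\ref{sec:geom}. Lemma~\ref{lem:iso} gives (a). It also gives $\Gamma=(1+o(1))G$, because a path to negative energy passes through size $N$, while the reference path reaches $Z$ and $H(Z)<0$.

Call $A$ ripe at $z$ if $|A\cap W_N(z)|\ge(1-\lambda)N$, where $\lambda>0$ is small in terms of $\delta$. Then (c) follows from Lemma~\ref{lem:iso}(c). For (d) use the path $A\cup W_i(z)$. We have $\min(i,N)-\lambda N\le|A\cap W_i(z)|\le i$, so Lemma~\ref{lem:iso}(a) and concavity give
\[
H(A\cap W_i(z))\ge\varphi(i)-C\lambda^{1-1/k}G-o(G)\ge H(W_i(z))-\delta G/2 .
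\]
Now apply \eqref{eq:sub}.

For (b), let $\hat A$ minimize $H$ among the supersets of $A$ with at most $N$ sites, and take it of maximal size. Since $H(\hat A)<(1-2\delta)G$, Lemma~\ref{lem:iso} gives $|\hat A|\le(1-c)N$ and $P(\hat A)\le2kG$. Fix $e\in\V_F$. The set $A^+=\hat A\cup(\hat A+e)$ has at most $|\hat A|+CG\le N$ sites. So every set between $A$ and $A^+$ has energy at least $H(\hat A)$.

Let $\gamma$ be the path from $\hat A$ to $\hat A+e$ given by Lemma~\ref{lem:transl}. Along it the volume changes by at most $CG$, so $H(\gamma_i)\le H(\hat A)+o(G)$. The path $\gamma\cap A$ starts at $A$ and satisfies
\begin{equation}\label{eq:trap}
H(\gamma_i\cap A)\le H(A)+H(\gamma_i)-H(\gamma_i\cup A)\le H(A)+o(G).
\end{equation}
By the first inequality, its endpoint has energy below $H(A)$ unless $A'=A\cup(\hat A+e)$ satisfies $H(A')=H(\hat A)$. In that case \eqref{eq:sub} gives $H(A^+)\le H(\hat A)+H(A')-H(\hat A\cap A')\le H(\hat A)$. This contradicts the maximality of $\hat A$.

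\emph{Case $k=1$.} Identify the sheet with $\Z$ and let $q=\max_{v\in\V_F}|v|$ in these coordinates. Then $G=\sum_{v\in\V_F}J_v|v|$. Intervals have perimeter at most $G$, and a set containing $q$ consecutive sites has perimeter at least $G$. Call $A$ ripe at $z$ if it contains the interval $W_q(z)$.

If $P(A)\le2G$ then $|A\triangle(A+1)|\le C$, because $\V_F$ generates $\Z$. So $A$ is a union of boundedly many intervals. We can therefore choose $N$, independent of $h$, such that every $A$ with $|A|=N$ and $P(A)\le2G$ is ripe. This gives (a), (c) and $G-hN\le\Gamma\le G$. Removing the rightmost site of a set does not increase its perimeter, which gives (b). Finally, \eqref{eq:sub} shows that each new site of the path $A\cup W_i(z)$ lowers the energy by at least $h$ when $A$ is ripe at $z$. This gives (d).
\end{proof}

From now on $h$ is so small that $\Gamma(F,h)$ and $\Gamma(F,h+)$ lie strictly between $(1-\delta)G$ and $(1+\delta)G$.

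\begin{lemma}\label{lem:Q}
Let $0<\eps\le h$. There is an increasing path from $\emptyset$, with $H\le\Gamma+\eps$, whose endpoint $Q$ is ripe and satisfies
\[
|Q|>N,\qquad(1-3\delta)G\le H(Q)<(1-2\delta)G .
\]
Moreover $Q$ is the only minimizer of $H$ among its subsets with at least $N$ sites.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:Q}]
We first find an increasing path to negative energy, following \cite{BS}. Consider sequences $\emptyset=\gamma_0,\gamma_1,\dots,\gamma_l$ of subsets of a fixed finite set, with $|\gamma_i\setminus\gamma_{i-1}|\le1$, $H(\gamma_i)\le\Gamma+\eps$ and $H(\gamma_l)<0$. They exist for a suitable length and a suitable finite set. Take one that minimizes $\sum_iH(\gamma_i)$, and then $\sum_i|\gamma_i|$.

Minimality gives $H(\gamma_{i-1}\cup\gamma_i)\ge H(\gamma_i)$, since otherwise the union could replace $\gamma_i$. Hence $H(\gamma_{i-1}\cap\gamma_i)\le H(\gamma_{i-1})$, and the intersection can replace $\gamma_{i-1}$. By minimality again, $\gamma_{i-1}\subset\gamma_i$.

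Now take a shortest increasing path $\gamma$ from $\emptyset$, with $H\le\Gamma+\eps$, whose endpoint $Q$ has at least $N$ sites and energy below $(1-2\delta)G$. By Proposition~\ref{prop:land}(a) and (c), $|Q|>N$ and $Q$ is ripe. If $S$ minimizes $H$ among the subsets of $Q$ with at least $N$ sites, then
\begin{equation}\label{eq:cut}
H(\gamma_i\cap S)\le H(\gamma_i)+H(S)-H(\gamma_i\cup S)\le H(\gamma_i).
\end{equation}
So $\gamma\cap S$ is also admissible, and $S=Q$.

For $k\ge2$ the set preceding $Q$ has energy at least $(1-2\delta)G$, and one flip changes $H$ by $O(1)=o(G)$. For $k=1$, compare $\gamma$ with the path that follows it for $N$ steps and then adds growing intervals. Each further step lowers the energy by at least $h$, so $h|Q|\le2\delta G+h(N+2)$. Since $P(Q)\ge G$, we get $H(Q)\ge(1-3\delta)G$ in both cases.
\end{proof}

\subsection{The restricted ensemble}
Fix $E=E(F)$ with $(1-\delta)G<E<\Gamma(F,h+)$. Choose $h'>h$ with $\Gamma(F,h')>E$, and an integer $N_1>N$ with $(h'-h)N_1>E$.

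\begin{definition}
A connected set is \emph{large} if it has at least $N_1$ sites, or if it has at least $N$ sites and energy below $(1-2\delta)G$. A finite set is \emph{supercritical} if it starts an increasing path, with $H<E$ throughout, whose endpoint contains a large set. Let $\cR_F$ be the family of finite sets with no supercritical subset and no component of $N_1$ or more sites.
\end{definition}

The family $\cR_F$ is closed under taking subsets, and its members contain no large set. By Proposition~\ref{prop:land}(a), every component of a set containing no large set has positive energy.

\begin{lemma}\label{lem:exit}
We have $\emptyset\in\cR_F$. There is $\rho_0=\rho_0(N_1)\ge r_0$ with the following property. If $A\in\cR_F$, $A\cup\{x\}\notin\cR_F$ and $A\cap\B(x,\rho_0)\subset B\subset A$, then
\[
\max\{H(B),H(B\cup\{x\})\}\ge E .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:exit}]
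Suppose that an increasing path $\gamma$ from $\emptyset$, with $H<E$, ends at a set $A$ containing a large set. If $|A|\ge N_1$, then $A$ has negative energy in the field $h'$, which contradicts $\Gamma(F,h')>E$. Otherwise let $S$ minimize $H$ among the subsets of $A$ with at least $N$ sites, so that $H(S)<(1-2\delta)G$. By \eqref{eq:cut} the path $\gamma\cap S$ stays below $E$, and so $S$ is ripe. Using Proposition~\ref{prop:land}(c)--(e) repeatedly, with a moving center, we continue from $S$ to negative energy while staying below $E$. This contradicts $\Gamma>E$. Thus $\emptyset\in\cR_F$.

Next we show that $B\cup\{x\}\notin\cR_F$. This is clear if $A\cup\{x\}$ has a component with at least $N_1$ sites. Otherwise $A\cup\{x\}$ has a supercritical subset $S\ni x$. Stop the path of $S$ at the first set $S^*$ that contains a large set. Let $y$ be the last site added, with $y=x$ if $S^*=S$. Then $S^*\setminus\{y\}$ contains no large set. So the component $D$ of $y$ in $S^*$ contains a large set and has at most $|\V|N_1+1$ sites, and all subsets of $S^*\setminus D$ have nonnegative energy. Intersecting the path with $D$ shows that $S\cap D$ is supercritical. This set must contain $x$, and so it lies in $\B(x,\rho_0)$ for a suitable $\rho_0$.

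Finally, suppose that $H(B\cup\{x\})<E$. Then $B\cup\{x\}$ has a supercritical subset $S\ni x$; if it has a component with at least $N_1$ sites, it is itself supercritical. Let $\gamma$ be the path of $S$, and let $S'$ minimize $H$ among the sets between $S$ and $B\cup\{x\}$. Then
\[
H(\gamma_i\cup S')\le H(\gamma_i)+H(S')-H(\gamma_i\cap S')\le H(\gamma_i),
\]
so $S'$ is supercritical. But $S'\setminus\{x\}\subset A$ is not, which forces $H(S'\setminus\{x\})\ge E$. By \eqref{eq:sub},
\[
H(B)\ge H(S'\setminus\{x\})+H(B\cup\{x\})-H(S')\ge E.\qedhere
\]
\end{proof}

\section{Lower bound of the relaxation time}\label{sec:lower}

Fix $E(F)$ as above for each flat of positive dimension, and fix a small $\eps>0$. Define $\theta(\{0\})=0$ and
\begin{equation}\label{eq:theta}
\theta(F)=\frac1{k+1}\Big(E(F)+\max\sum_{i=1}^k\theta(F_i)\Big)-\eps,
\end{equation}
with the same maximum as in \eqref{eq:kappa}. For a given flat $F$ of dimension $k\ge1$ we write
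\[
T=e^{\beta\theta(F)},\qquad T_n=e^{\beta\theta(F_n)},\qquad\tau=e^{\beta\delta G},\qquad L=\tau^{d+5}.
\]
By Proposition~\ref{prop:barrier}, for small $h$ and $\eps$,
\begin{equation}\label{eq:scales}
T=e^{\beta(1+O(\delta))G/(k+1)},\qquad1\le T_n\le\tau .
\end{equation}
We shall prove, by induction on $k$, that in an $F$-tube a front with normal $n$ moves at speed $O(1/T_n)$.

\subsection{Metastability of tubes}
Let $U$ be an $F$-tube. All processes in this subsection have plus spins frozen outside $U$. The \emph{process in $\Lambda\subset U$} has, in addition, minus spins frozen on $U\setminus\Lambda$. Let $H_U(A)$ be the energy of a finite set $A\subset U$ relative to $\emptyset$. The \emph{sections} of $A$ are its intersections with the $F$-sheets $\Sigma$. Components now refer to $\V$, and $F$-components to $\V_F$.

The components of members of $\cR_F$ have bounded size and positive energy. So there is $N_2$ such that $\sum_\Sigma H_F(A\cap\Sigma)\ge E$ whenever $|A|\ge N_2$ and all sections of $A$ are in $\cR_F$. Let $\cR_U$ consist of the finite sets whose sections are in $\cR_F$ and whose components have fewer than $N_2$ sites.

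We take the width of $U$ large in terms of $N_2$. By Lemma~\ref{lem:geom}(b), a line $x+\Z v$ with $v\in\V\setminus F$ that meets $U$ does so in a long interval. The number of disagreements along this line cannot decrease unless $A$ fills the interval. Hence
\begin{equation}\label{eq:sheets}
H_U(A)\ge\sum_\Sigma H_F(A\cap\Sigma)
\end{equation}
whenever the components of $A$ have at most $|\V|N_2+1$ sites.

The \emph{restricted process} in a finite set $\Lambda\subset U$ suppresses the flips that leave $\cR_U$. We call such an attempt a \emph{violation}. This process is reversible for the measure $\mu_\Lambda\propto e^{-\beta H_U}\mathbf 1_{\cR_U}$ on subsets of $\Lambda$.

\begin{lemma}\label{lem:tube}
\begin{enumerate}
\item Under $\mu_\Lambda$, violations at a given site occur at rate at most $Ce^{-\beta E}$, uniformly in $\Lambda$.
\item If $\emptyset\ne A\in\cR_U$ and $H_U(A)<(1-2\delta)G$, there is a path through subsets of $A$, to a set of lower energy, along which $H_U\le H_U(A)+\delta G/2$.
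\item Let $k\ge2$ and $G'=G(F_n)$. If $A\in\cR_U$ and $H_U(A)<G'$, then $A$ can be emptied site by site in such a way that the increases of energy add up to at most $\delta G'/2$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
(a) Let $A\in\cR_U$ and $A\cup\{x\}\notin\cR_U$. Let $B$ be the union of the components of $A$ that meet $\B(x,\rho_0)$. There are boundedly many possible $B$. The product of $\mu_\Lambda(A)$ and the flip rate is
\[
\mu_\Lambda(A\setminus B)\exp\big(-\beta\max\{H_U(B),H_U(B\cup\{x\})\}\big).
\]
If the section of $A\cup\{x\}$ through $x$ is not in $\cR_F$, the maximum is at least $E$ by Lemma~\ref{lem:exit} and \eqref{eq:sheets}. Otherwise $B\cup\{x\}$ has at least $N_2$ sites, and the same bound holds. Sum over $A\setminus B$ and $B$.

(b) Take a component of $A$ and the form $\ell$ given by Lemma~\ref{lem:geom}(b) at one of its sites. Choose an $F$-component $A_0$ inside it on which $\ell$ is minimal. For $x\in A_0$ and $\ell(v)<0$ we have $x+v\in U\setminus A$. So removing sites from $A_0$ does not increase the energy of the bonds that are not parallel to $F$. By \eqref{eq:sheets}, $H_F(A_0)<(1-2\delta)G$. Since $A_0$ is not large, $|A_0|<N$. Apply Proposition~\ref{prop:land}(b) to $A_0$.

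(c) Perturb $\ell$ so that it is nonzero on all of $\V$, and remove the sites of each component in increasing order of $\ell$. Each removal costs at most $h$. Every $F$-component $A_0$ of $A$ has $H_F(A_0)<G'=O(h^{-(k-2)})$, and so has fewer than $N$ sites. By Lemma~\ref{lem:iso}(b), with constants independent of $h$,
\[
h|A_0|\le Ch\,(G')^{1/(k-1)}H_F(A_0)\le Ch^{1/(k-1)}H_F(A_0).
\]
Summing and using \eqref{eq:sheets} gives $h|A|\le\delta G'/2$.
\end{proof}

Put $r=(N_2+2)r_0$. Let $\xi^s_t(x)$ be the spin at $x$ at time $t$ in the process in $U\cap\B(x,r)$ started from $\emptyset$ at time $s$. The next lemma says that the restricted process is local in space and time.

\begin{lemma}\label{lem:local}
Let $\hat Y$ be the stationary restricted process in a finite set $\Lambda\supset U\cap\B(x,r)$. Then
\[
\Pp\big(\hat Y_\tau(x)>\xi^0_\tau(x)\big)\le C\tau^{k+1}e^{-\beta(1-2\delta)G}.
\]
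\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $O$ be the union of the components of $\hat Y_0$ that are not contained in $\B(x,r)$. Obtain $\Lambda'$ from $U\cap\B(x,r)$ by deleting $O$ and its neighbors. Then $x\in\Lambda'$. Given $O$, the set $\hat Y_0\cap\Lambda'$ has the Gibbs law in $\Lambda'$ conditioned on $\{A:A\cup O\in\cR_U\}$.

Let $\zeta$ be the process in $\Lambda'$ started from $\hat Y_0\cap\Lambda'$, and let $\hat\zeta$ be its version restricted to this event. Then $O\cup\hat\zeta_t$ has law $\mu_\Lambda$ for every $t$. By Lemma~\ref{lem:tube}(a), $\zeta=\hat\zeta$ up to time $\tau$ except with probability $C\tau e^{-\beta E}$. Therefore
\[
\Pp(\zeta_\tau(x)=+1)\ge\Pp(\hat Y_\tau(x)=+1)-C\tau e^{-\beta E}.
\]
On the other hand, by monotonicity and finite speed of propagation, $\zeta_\tau(x)\le\hat Y_\tau(x)$ unless $\hat Y$ has a violation in $\B(x,c_0\tau)\times[0,\tau]$. This has probability at most $C\tau^{k+1}e^{-\beta E}$. The two estimates together give
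\[
\Pp\big(\hat Y_\tau(x)>\zeta_\tau(x)\big)\le C\tau^{k+1}e^{-\beta E}.
\]

By stationarity, the energy of $\hat\zeta$ stays below $(1-2\delta)G$ up to time $\tau$, except with probability $C\tau e^{-\beta(1-2\delta)G}$. By Lemma~\ref{lem:tube}(b) and (F1), $\zeta$ then visits $\emptyset$ before time $\tau$, outside an SES event. After this visit $\zeta(x)\le\xi^0(x)$ by monotonicity.
\end{proof}

\subsection{Seeds and regular cells}
A \emph{cell} is the intersection of $U$ with a cube of a grid of mesh $L$. Let $I_j=[jL,(j+1)L]$. Let $Y^j$ be the process in $U$ started from $\emptyset$ at time $(j-1)L$, and write $\xi^{[j]}=\xi^{(j-1)L}$.

\begin{definition}
Let $\mathsf c$ be a cell and $w$ a constant. The pair $(\mathsf c,j)$ is
\begin{itemize}
\item a \emph{seed} if $Y^{j-1}$ and $Y^j$ differ somewhere in $\mathsf c$ at time $jL$;
\item \emph{quiet} if $Y^j_t(x)=\xi^{[j]}_t(x)$ for all $t\in I_j$ and all $x\in U$ within distance $3c_0L$ of $\mathsf c$;
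\item \emph{regular} if it is quiet and the following holds for all $n\in\N_F$ and $a\in\R$. The process in $U$ started at time $jL$ from $Y^j_{jL}\cup\{n\le a\}$ agrees with $Y^j$, during $I_j$, on $\mathsf c\cap\{n>a+wL/T_n\}$.
\end{itemize}
\end{definition}

We always work on the event of finite speed of propagation. There, these events coincide with versions determined by the clocks of $U$ within distance $CL$ of $\mathsf c$. Irregularity of $(\mathsf c,j)$ uses only the times in $I_{j-1}\cup I_j$. We use these local versions whenever we appeal to independence.

\begin{lemma}\label{lem:seed}
A pair $(\mathsf c,j)$ is a seed with probability at most $CL^{k+1}e^{-\beta E}$. It fails to be quiet with probability at most $e^{-\beta(1-O(\delta))G}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:seed}]
Run the stationary restricted process $\hat Y$ in the $10c_0L$-neighborhood of $\mathsf c$ during $[(j-2)L,(j+1)L+1]$. It has no violation, except with probability $CL^{k+1}e^{-\beta E}$. In the absence of violations, for $t\ge jL$ and $x$ within distance $3c_0L$ of $\mathsf c$,
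\[
\xi^{t-\tau}_t(x)\le\xi^{[j]}_t(x)\le Y^j_t(x)\le Y^{j-1}_t(x)\le\hat Y_t(x).
\]
For the first bound, sum Lemma~\ref{lem:local} over the $O(L^k)$ sites of $\mathsf c$ at time $jL$. The sum is at most $CL^{k+1}e^{-\beta E}$, since $L\ge\tau^{k+4}$ and $E\le(1+\delta)G$.

For the second, a discrepancy at a site persists for a unit of time with probability at least $e^{-2}$. So it suffices to integrate Lemma~\ref{lem:local} over time and to sum over sites. This costs a factor $CL^{k+1}=e^{\beta O(\delta)G}$.
\end{proof}

\begin{proposition}[Speed of a front]\label{prop:speed}
For each flat $F$ of positive dimension and each large enough power of two $R$, there is $w$ such that, in every $F$-tube of width $R$, a pair $(\mathsf c,j)$ is irregular with probability at most $e^{-\beta(1-O(\delta))G}$.
\end{proposition}

Before proving this, we derive its consequences for a given flat. Define the seminorm
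\[
\|x\|=\max_{n\in\N_F}|n(x)|\,T_n/T .
\]
Its balls will be called \emph{plugs}. A plug of radius $\rho$ meets at most $C\rho^kL^{-k}\prod_i(T/T_{n_i})$ cells, where $n_1,\dots,n_k$ attains the maximum in \eqref{eq:theta}. By Lemma~\ref{lem:seed} and \eqref{eq:theta},
\begin{equation}\label{eq:count}
\mathbb E\,\#\{\text{seeds }(\mathsf c,j):\ \mathsf c\text{ meets the plug},\ 1\le j\le T/L\}\le C\rho^ke^{-\eps\beta}.
\end{equation}

Call an index $0\le j\le T/L$ \emph{bad} for a plug if $(\mathsf c,j)$ is irregular for some cell that meets the plug. By Proposition~\ref{prop:speed} and \eqref{eq:scales}, the expected number of bad indices is at most $C\rho^kT^{k+1}e^{-\beta(1-O(\delta))G}=e^{\beta O(\delta)G}$. Indices of equal parity are independent. Hence, for fixed $\rho$,
\begin{equation}\label{eq:badidx}
\Pp\big(\text{the plug has more than }T/(L\tau^2)\text{ bad indices}\big)\ \text{is SES}.
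\end{equation}
Call a cell \emph{flawed} if $(\mathsf c,j)$ is irregular for some $0\le j\le T/L$. Then
\begin{equation}\label{eq:flaw}
\Pp(\mathsf c\text{ is flawed})\le Te^{-\beta(1-O(\delta))G}\le e^{-\beta G/3}.
\end{equation}

Given $D\subset U$, call a cell \emph{marked} if it meets $D$ or is a seed for some $1\le j\le T/L$.

\begin{lemma}[Confinement]\label{lem:conf}
For each $m$ there is $\rho=\rho(m,w)$ with the following property. Let $x_0\in U$. Suppose that every plug of radius $\rho$ centered within distance $T^2$ of $x_0$ meets at most $m$ marked cells and has at most $T/(L\tau^2)$ bad indices. Suppose also that the plug of radius $\rho$ centered at $x_0$ meets no marked cell. Then the process $X$ in $U$ started at time $0$ from $Y^0_0\cup D$ satisfies
\[
X_t(x_0)\le Y^j_t(x_0)\qquad\text{for all }t\in I_j\cap[0,T].
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:conf}]
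Put $g=2w+1$ and $\rho=(2m+2)(g+2)$. Cover each marked cell within distance $4c_0T$ of $x_0$ by a plug of radius one. Whenever two plugs, of radii $\rho_1$ and $\rho_2$, have centers at $\|\cdot\|$-distance at most $\rho_1+\rho_2+2g+1$, replace them by one plug of radius $\rho_1+\rho_2+g+1$ that contains both.

A plug built from $p$ cells has radius at most $p(g+2)$. We always have $p\le m$, because the first plug with $p>m$ would have $p\le2m$, contrary to the hypothesis. When the final plugs are enlarged by $g$, they remain at mutual $\|\cdot\|$-distance more than one, and none contains $x_0$.

Write the $i$-th final plug as $\Pi_i(0)=\bigcap_n\{n\le a_{i,n}(0)\}$. Define $\Pi_i(j+1)$ from $\Pi_i(j)$ as follows. If $j$ is not bad for the concentric plug of radius $\rho$, increase each $a_{i,n}$ by $wL/T_n$. Otherwise increase it by $c_0L|n|$. Since $T_n\le\tau$, the total increase is at most $gT/T_n$. So $\Pi_i(j)$ stays inside the enlarged plug.

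We claim that at time $jL$, within distance $4c_0T-jc_0L$ of $x_0$, all sites where $X>Y^j$ lie in $\bigcup_i\Pi_i(j)$. This holds for $j=0$. Assume it for $j$, and take a site $x$ of the next region that is outside $\bigcup_i\Pi_i(j+1)$. The ball $\B(x,c_0L)$ has $\|\cdot\|$-diameter $o(1)$, so it meets at most one $\Pi_i(j)$.

If it meets none, then $X\le Y^j$ at $x$ during $I_j$ by finite speed of propagation. If it meets $\Pi_i(j)$, choose $n$ with $n(x)>a_{i,n}(j+1)$ and compare $X$ with the process started from $Y^j_{jL}\cup\{n\le a_{i,n}(j)\}$. We get the same conclusion, by regularity if $j$ is not bad and by finite speed of propagation if it is. Finally, at time $(j+1)L\le T$ we have $Y^j=Y^{j+1}$ outside the marked cells. This proves the claim, and the case $x=x_0$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:speed}}
If $k=1$ then $T_n=1$, and finite speed of propagation shows that quiet pairs are regular for a suitable $w$.

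Let $k\ge2$, fix $n\in\N_F$, and assume the proposition for $F'=F_n$. Primes denote objects attached to $F'$; in particular $T'=T_n$. Fix an admissible width $R'$ for $F'$ with $\eta R'\ge r'+r_0$, and let $U$ have a width $R>R'$. By Lemma~\ref{lem:geom}(c), for each site $y\in U$ there is an $F'$-tube $U_y$ of width $R'$ with
\begin{equation}\label{eq:subtube}
U\cap\B(y,r'+r_0)\subset U_y\subset U .
\end{equation}
As sets of sites, only boundedly many of these tubes pass within a given bounded distance of any point.

Divide $I_j$ into rounds of length $T'$, and let $s$ be the beginning of a round. In each $U_y$, with plus spins outside $U_y$, define the objects of the previous subsection with $s$ as the origin of time. To define marked cells we use the set
\[
D=\{x\in U:\ \xi^{[j]}_s(x)>\xi^{s-L'}_s(x)\},
\]
where both local processes are those of $U$. The initial background $Y'^{\,0}$ of $U_y$ starts at time $s-L'$, so it dominates $\xi^{s-L'}$ on $U_y$. Hence, if $(\mathsf c,j)$ is quiet, then within distance $3c_0L$ of $\mathsf c$,
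\begin{equation}\label{eq:init}
Y^j_s\cap U_y\subset Y'^{\,0}_s\cup D .
\end{equation}

\emph{Step 1: marked cells are rare.} The process that defines $\xi^{[j]}(x)$ is dominated by the stationary restricted process in $U\cap\B(x,r)$, except with probability $CLe^{-\beta E}\le e^{-\beta G'}$. The latter has energy below $G'$ throughout $[s-L',s]$, except with probability $CL'e^{-\beta G'}$. From such a state, Lemma~\ref{lem:tube}(c) lets it reach $\emptyset$ in unit time with probability at least $ce^{-\beta\delta G'/2}$. So it visits $\emptyset$ during $[s-L',s]$ outside an SES event, and then $x\notin D$. We obtain
\[
\Pp(x\in D)\le CL'e^{-\beta G'}\le T'e^{-\beta E'}.
\]
Together with \eqref{eq:count} and \eqref{eq:theta}, this shows that a plug of $U_y$ of radius $\rho$ meets on average at most $C_\rho e^{-\eps\beta}$ marked cells.

\emph{Step 2: a good event.} Put $\|x\|_*=\|x\|'+\operatorname{dist}(x,F')$. This is a norm on $\R^d$, we have $|n(x)|\le C\|x\|_*$, and the cells of the tubes $U_y$ have bounded $\|\cdot\|_*$-diameter. Whether such a cell is marked or flawed depends only on the clocks within distance $CL'$ of the cell and within distance $r$ of its tube. These events therefore have a dependency graph of bounded degree.

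It follows that there is $m$ such that, for every fixed $\rho$ and large $\beta$, the following hold with probability at least $1-e^{-2\beta G}$, in all rounds and within distance $L^2$ of $\mathsf c$.
\begin{enumerate}[label=(\roman*)]
\item Each $\|\cdot\|_*$-ball of radius $\rho$ meets at most $m$ marked cells of the tubes $U_y$.
\item Each plug of radius $\rho$ in each $U_y$ has at most $T'/(L'\tau'^2)$ bad indices.
\item Each family of flawed cells of the tubes $U_y$ with connected union has at most $m$ members.
\end{enumerate}
Indeed, $m+1$ cells include at least $cm$ independent ones, with $c$ independent of $\rho$. By Step~1 and \eqref{eq:flaw}, a failure of (i) or (iii) at a given place has probability at most $C_{\rho,m}e^{-c'm\beta}$, with $c'>0$ independent of $\rho$ and $m$. For large $m$ this beats the $e^{O(\beta G)}$ choices of round and place. Property (ii) follows from \eqref{eq:badidx}.

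\emph{Step 3: one round.} Assume (i)--(iii), with $\rho$ large in terms of $m$, and assume that $(\mathsf c,j)$ is quiet. Let $X$ be the process in $U$ started at time $jL$ from $Y^j_{jL}\cup\{n\le a\}$. Without changing $X$ on $\mathsf c$ during $I_j$, we may keep only the part of the half-space within distance $c_0L$ of $\mathsf c$. The discrepancies between $X$ and $Y^j$ then stay within distance $2c_0L$ of $\mathsf c$.

Suppose that at time $s$ all discrepancies lie in $\{n\le a_s\}$. Let $y$ be a site that is discrepant at some time $t$ of the round, with $n(y)>a_s+CR'$. Then $U_y\subset\{n>a_s\}$. By \eqref{eq:init}, $X_t(y)\le X'_t(y)$, where $X'$ is the process in $U_y$ started at time $s$ from $Y'^{\,0}_s\cup D$.

If the cell of $y$ in $U_y$ were not flawed, and no marked cell of $U_y$ were within $\|\cdot\|'$-distance $\rho(m,w')$ of $y$, Lemma~\ref{lem:conf} would give, for the appropriate index $j'$,
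\[
X_t(y)\le X'_t(y)\le Y'^{\,j'}_t(y)=\xi'^{[j']}_t(y)\le Y^j_t(y).
\]
The last inequality holds because, by \eqref{eq:subtube}, $\xi'^{[j']}(y)$ comes from a process in a subset of $U$, started from $\emptyset$ after time $(j-1)L$. So $y$ lies in a flawed cell, or within $\|\cdot\|_*$-distance $\rho_*$ of a marked cell, where $\rho_*$ depends on $m$ but not on $\rho$.

A discrepancy can only appear next to an existing one. Thus a discrepancy in $\{n>a_s+w_1\}$ during the round produces a path of neighboring sites $y$ as above whose $\|\cdot\|_*$-diameter is at least $cw_1-C$. Stop the path when its distance from its first site reaches a value $w_2$. If $\rho$ is large enough, (i) shows that at most $m$ marked cells come within distance $\rho_*$ of it. If $w_2$ is large in terms of $m$ and $\rho_*$, a piece of the path avoids their $\rho_*$-neighborhoods and is too long to be covered by $m$ cells. This contradicts (iii).

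We choose $m$, then $w_2$, then $w_1$ and $\rho$. With these choices the discrepancies stay in $\{n\le a_s+w_1\}$ throughout the round. There are at most $2L/T_n$ rounds, and the good event does not depend on $a$. Taking $w=2w_1$, for the largest $w_1$ over $n\in\N_F$, and using Lemma~\ref{lem:seed} completes the induction.\qed

\subsection{Proof of Theorem~\ref{thm:main} for $a<\kappa(h+)$}
Take each $E(F)$ close to $\Gamma(F,h+)$, and $\eps$ small, so that $\theta(\R^d)>a$. Apply Lemma~\ref{lem:conf} with $U=\Z^d$, $D=\emptyset$ and $x_0=0$. For large $m$ its hypotheses hold with probability tending to one, by \eqref{eq:count}, \eqref{eq:badidx} and the independence argument of Step~2. So for $t=e^{\beta a}\in I_j$, with probability tending to one,
\[
\sigma_t(0)\le Y^j_t(0)=\xi^{[j]}_t(0),
\]
where the equality comes from Lemma~\ref{lem:seed}. Except with probability $CLe^{-\beta E}$, the last process is dominated by a stationary restricted process in a fixed box. That process is empty at time $t$ with probability tending to one. Hence $\Pp(\sigma_t(0)=+1)\to0$, and translation invariance gives the statement for local functions.\qed

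\section{Upper bound of the relaxation time}\label{sec:upper}

Fix a small $\eps\in(0,h)$. In this section we put $\theta(\{0\})=\eps$ and
\begin{equation}\label{eq:thetaplus}
\theta(F)=\frac1{k+1}\Big(\Gamma(F)+\max\sum_{i=1}^k\theta(F_i)\Big)+\eps .
\end{equation}
We define $T$, $T_n$ and $\tau$ as before, with $T=e^{\eps\beta}$ for $F=\{0\}$. Then \eqref{eq:scales} holds, and also $e^{\beta(\Gamma(F_n)+2\eps)}\le\tau$. All sites and times considered are bounded by $T_*=e^{2\beta\theta(\R^d)}$. Fix an integer $m$ with $hm>2(d+2)\theta(\R^d)$ and $hm>2G(F)$ for all $F\ne\{0\}$. The \emph{process in} a set now has minus spins frozen outside it.

\subsection{Solid sets}
A layer grows on a substrate that itself fluctuates. The following notions control these fluctuations.

\begin{definition}
A finite set $S$ is \emph{solid} if every nonempty $D\subset S$ with $|D|\le m$ contains a site $x$ such that, for each $v\in\V$, one of $x\pm v$ lies in $S\setminus D$. A set is \emph{$p$-tame} if it is a union of solid sets of diameter at most $p$. A set $\Omega$ \emph{supports} a subset $X$ of an $F$-sheet if $\Omega$ is disjoint from this sheet and, for all $x\in X$ and $v\in\V\setminus F$, exactly one of $x\pm v$ lies in $\Omega$.
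\end{definition}

Finite unions of solid sets are solid. In any configuration, up to $m$ holes of a solid set can be filled one at a time, each flip lowering the energy by at least $h$.

Let a $p$-tame set $\Omega$ support an $R$-block $X$, with $R\ge R_0$ and $R_0$ a large constant. For each site of $\Omega$ fix a solid piece of diameter at most $p$ containing it. Let $S(X)$ be the union of the pieces of the neighbors of $X$ in $\Omega$. Then $S(X)\cup X$ is solid. Indeed, if $D$ meets $S(X)$ we use the solidity of $S(X)$. Otherwise we take an $F$-component of $D$, the form $\ell$ of Lemma~\ref{lem:geom}(a), and a site of the component that minimizes $\ell$. For $F=\{0\}$ a block is one site and the statement is immediate.

By Lemma~\ref{lem:geom}(a), an $R$-round set $Y$ with $\eta R\ge R_0$ is a union of $R_0$-blocks. If $\Omega$ supports $Y$, then $\Omega\cup Y$ is therefore $(2p+CR_0)$-tame. Define $p_d=0$ and $p_{k-1}=2p_k+CR_0$, and put $p_*=p_{-1}$.

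A set is \emph{full} when all its spins are plus. A site is \emph{occupied by time $t$} if it belongs to a solid set of diameter at most $p_*$ that has been full, in the process $\sigma$, at some time up to $t$. Let $\mathcal G$ be the event that each solid set of diameter at most $p_*$, once full, has fewer than $m$ minus spins until time $T_*$. Comparing with the process in that set and using (F2), we get
\[
\Pp(\mathcal G^c)\le CT_*^{d+1}e^{-\beta hm}\to0 .
\]

A bounded set is \emph{swept} during a unit time interval if none of its down-clocks rings, while its up-clocks ring in as many complete successive rounds as it has sites. This has a positive probability independent of $\beta$. On $\mathcal G$, a set of occupied sites is full after a sweep of its $p_*$-neighborhood.

\subsection{Nucleation on a substrate}

\begin{lemma}\label{lem:nucl}
Let $\dim F\ge1$, let $X$ be an $R$-block with $R\ge R_0$ fixed, and let $S$ be a solid set that supports $X$. The process in $S\cup X$ started from $S$ becomes full before time $3\tau^6$ with probability at least $c\tau^6e^{-\beta(\Gamma(F)+\eps)}$.
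\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:nucl}]
Normalize $H(S)=0$. By the definition of support, $H(S\cup A)=H_F(A)$ for $A\subset X$. For $D\subset S$ with $|D|\le m$ we have
\[
H((S\setminus D)\cup A)\ge H_F(A)+h|D|,
\]
and this state has stability level zero if $D\ne\emptyset$. If $R_0$ is large, we can place the set $Q$ of Lemma~\ref{lem:Q} inside $X$, ripe at a point $z$ with $z+(C_1/h)K_F$ inside the polytope of $X$. All nonempty subsets of $Q$ have positive energy.

\emph{Reaching $S\cup Q$.} Consider the process in $S\cup Q$. Let $\mathcal C$ be the set of states joined to $S$ by a path with $H\le\Gamma+\eps$. It contains $S\cup Q$, and its states have $|D|<m$. Within $\mathcal C$, every state other than $S$ has stability level at most $5\delta G$. For energies at least $(1-3\delta)G$ this is seen by returning to $S$. For smaller energies, either $D\ne\emptyset$, or $0<|A|<N$ and Proposition~\ref{prop:land}(b) applies.

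By (F2), the chain leaves $\mathcal C$ before time $2\tau^6$ with probability $o(\tau^6e^{-\beta(\Gamma+\eps)})$. So we may restrict it to $\mathcal C$. By (F1), its excursions from $S$ then last at most $\tau^6$, outside an SES event. By (F2), it is at $S$ at any given time with probability $1-o(1)$. Let $q$ be the probability that an excursion reaching $S\cup Q$ starts before time $\tau^6$. By (F3),
\[
q\ge ce^{-\beta(\Gamma+\eps)}\tau^6(1-o(1)-q).
\]
Hence $S\cup Q$ is reached before time $2\tau^6$ with probability at least $c\tau^6e^{-\beta(\Gamma+\eps)}$.

\emph{Filling $X$.} Restart from $S\cup Q$, and let $t=e^{\beta(\delta G/2+\eps')}$ with $\eps'$ small. By (F2), with probability tending to one, the process in $S\cup Q$ stays below $(1-\delta)G$ up to time $t$. It then keeps $|A|>N$ and $|D|<m$. Among such states $S\cup Q$ is the only minimizer, so by (F2) it is the state at time $t$ with probability tending to one.

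By monotonicity and \eqref{eq:fixedtime}, the process in $S\cup X$ is therefore, at time $t$ and with probability tending to one, in a state $S\cup A$ with $A\supset Q$ and stability level greater than $\delta G/2$. The block $X$ is the union of the sets $Z(y)$ over a convex set of centers $y$ that contains $z$. If $A\ne X$, Proposition~\ref{prop:land}(c) gives a center $y$ such that $A$ is ripe at $y$ and $Z(y)\not\subset A$. By parts (d) and (e), the stability level is then at most $\delta G/2$. So $A=X$.
\end{proof}

A \emph{trial} at $X$ consists of a sweep of the $p_*$-neighborhood of $S(X)$, followed by the event of Lemma~\ref{lem:nucl} with $S=S(X)$. It depends on the clocks in a bounded region during a time $4\tau^6$, and it succeeds with probability at least $c\tau^6e^{-\beta(\Gamma+\eps)}$. On $\mathcal G$, if $\Omega$ is $p_k$-tame and occupied, a successful trial makes $S(X)\cup X$ full. All sites of $X$ are then occupied, since $X$ is a union of $R_0$-blocks.

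\subsection{Growth}

\begin{proposition}\label{prop:fill}
Let $\dim F=k$, let a $p_k$-tame set $\Omega$ support an $R$-block $Y$, and let $s\ge0$. Outside an event whose probability is SES, uniformly in $\Omega$, $Y$ and $s$, the following holds on $\mathcal G$. If $\Omega$ is occupied by time $s$, then $Y$ is occupied
\begin{enumerate}
\item by time $s+e^{\beta(\Gamma(F)+2\eps)}$, when $R=R_0$;
\item by time $s+CT$, when $R\ge C'T$ and $C'$ is a large constant.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:fill}]
For $k=0$ one sweep suffices, and it occurs within time $e^{\eps\beta}$ outside an SES event. Let $k\ge1$. Part (a) follows by repeating independent trials. We prove (b) by induction.

Fix an origin in the sheet $\Sigma$ of $Y$. For integers $a=(a_n)$ put $Y(a)=\{x\in\Sigma:n(x)\le a_n\text{ for all }n\in\N_F\}$. A \emph{move} in direction $n$ increases $a_n$ by one. Suppose that the sets before and after the move lie in $Y$ and are $R'$-round, with $\eta R'\ge R_0$.

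By Lemma~\ref{lem:geom}(a), the new layer is a union of $R''$-blocks of $F_n$-sheets, for any $R''\le\eta R'$. The same lemma shows that, for $x$ in this layer and $v\in\V_F\setminus F_n$, exactly one of $x\pm v$ lies in $Y(a)$. So the layer is supported by the $p_{k-1}$-tame set $\Omega\cup Y(a)$. By induction, if $Y(a)$ is occupied, the layer is occupied within time $\tau$. If $R'\ge\tau^2$, it is occupied within time $CT_n$. We shall use exponentially many moves, so the exceptional events remain SES.

\emph{Finding a droplet.} Let $z$ be the center of $Y$, and let $x\in\Sigma$ satisfy
\begin{equation}\label{eq:inner}
n(x-z)\le Rb_n-2T/T_n\qquad\text{for all }n\in\N_F .
\end{equation}
Put $\Pi=\{y\in F:|n(y)|\le T/T_n\text{ for all }n\}$. Let $n_1,\dots,n_k$ attain the maximum in \eqref{eq:thetaplus}. If $n=\sum_i\alpha_in_i$ and $\alpha_i\ne0$, then $n$ can replace $n_i$ in this basis, so $T_n\le T_{n_i}$. Hence $\Pi$ contains the parallelepiped $\{|n_i(y)|\le cT/T_{n_i},\ 1\le i\le k\}$.

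During $[s,s+T]$ we can therefore make at least $cT\tau^{-6}\prod_i(T/T_{n_i})$ independent trials, at $(R_0/\eta)$-blocks centered in $x+\Pi$. By \eqref{eq:thetaplus}, the expected number of successes is at least $ce^{\eps\beta}$. Outside an SES event, one such block, with center $y$, is occupied by time $s+T$. For each possible $y$ the following schedule is deterministic, so a union bound over $y$ applies.

\emph{Carrying it to $x$.} First dilate the block about $y$ until it is a $\tau^2$-block. This needs $O(\tau^2)$ moves, and time $O(\tau^3)\le T$. Then slide its center along the segment from $y$ to $x$. The integer parts that define the block change monotonically. A decrease only passes to a subset, and there are at most $T/T_n+1$ moves in direction $n$. All intermediate sets are round, and they lie in $Y$ by \eqref{eq:inner}. The time spent is at most $\sum_n(T/T_n+1)CT_n\le CT$. Thus all sites satisfying \eqref{eq:inner} are occupied by time $s+CT$.

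\emph{Reaching the boundary.} These sites form an $R$-round set, because $R\ge C'T$. We enlarge it to $Y$ through $R$-round sets, with at most $2T/T_n+1$ moves in each direction $n$. This again takes time $O(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $a>\kappa(h)$]
Choose $\eps$ so that $\theta(\R^d)<a$. Apply Proposition~\ref{prop:fill}(b) with $F=\R^d$ and $\Omega=\emptyset$, followed by a sweep. With probability tending to one, the solid $R_0$-block $S$ centered at the origin is full at some time before $t=CT$. Restart from that time and compare with the process in $S$. By (F2), the block is full at time $t$ with probability tending to one.

Since $\sigma_0$ is the minimal configuration, $\Pp(\sigma_t(0)=+1)$ is nondecreasing in $t$. So it also tends to one for $t=e^{\beta a}$, and translation invariance completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ex}]
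In (a) the flats are the coordinate subspaces. With $u(I)=(|I|+1)\kappa(\R^I)$, the recursion reads $u(I)=\Gamma(\R^I)+|I|^{-1}\sum_{i\in I}u(I\setminus\{i\})$. Iterating gives the formula.

A line containing a single pair $\pm v$ has $\Gamma=2J_v-h$ and $\kappa=J_v-h/2$. This gives (b).

The two-dimensional flats of the body centered lattice all carry square lattices. Those of the face centered lattice carry square or triangular lattices, and three of the triangular ones have trivial intersection. By Proposition~\ref{prop:barrier}, $\Gamma_{\rm tri}\sim12J^2/h$ exceeds $\Gamma_{\rm sq}\sim4J^2/h$. This gives (c).
\end{proof}

\section{Zonotopes and sets of small perimeter}\label{sec:zono}

\begin{proof}[Proof of Lemma~\ref{lem:geom}]
(a) By scaling, take $R=1$ and $z=0$. By compactness there is $\eta'>0$ with the following property. If $n(y)\le b_n+\eta'$ for all $n$, then the constraints with $n(y)\ge b_n-\eta'$ are all tight at one point of $K_F$, and hence at one vertex.

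This vertex maximizes a form $\ell$ that is nonzero on $\V_F$, so it equals $\sum_{\ell(v)>0}J_vv$. A constraint $n$ that is tight there satisfies $n(v)\le0$ whenever $\ell(v)<0$. Moving in these directions does not increase such an $n$. The other constraints have slack at least $\eta'-C\eta$ near $y$. The inclusion follows for small $\eta$.

(b) Apply the same argument to the image of $K$ in $\R^d/F$.

(c) By scaling and iteration it suffices to treat $R=2R'$ and $U=F+K$, allowing $F=\{0\}$. Let $y\in U$. Take the smallest face of the image of $K$ in $\R^d/F$ that contains the image of $y$. Its preimage in $K$ is a face containing all directions of $F$, and its relative interior contains a point $y'\in y+F$.

The constraints of $K$ that are tight at $y'$ vanish on $F$, so $K$ and $U$ coincide near $y'$. The image of $K$ under the homothety with center $y'$ and ratio $1/2$ is thus a neighborhood of $y'$ in $U$, and it is contained in $U$. Translating by $y-y'$ gives such a neighborhood of $y$. Since $U$ is compact modulo $F$, these neighborhoods have a positive Lebesgue number.
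\end{proof}

In the remaining proofs we identify $\Lambda_F$ with $\Z^k$, $k\ge2$, and write $P=P_F$. The support function of $K_F$ is $\psi(\nu)=\sum_{v\in\V_F}J_v(v\cdot\nu)_+$. We use the quantitative Wulff inequality of \cite{FMP}. For a set $\mathsf E\subset\R^k$ of finite perimeter and finite positive volume,
\begin{equation}\label{eq:wulff}
\int_{\partial^*\mathsf E}\psi(\nu)\ge k|K_F|^{1/k}|\mathsf E|^{1-1/k}\big(1+c\,\alpha(\mathsf E)^2\big),
\end{equation}
where $\alpha(\mathsf E)$ is the infimum of $|\mathsf E\triangle(z+sK_F)|/|\mathsf E|$ over $z$, with $s^k|K_F|=|\mathsf E|$.

\begin{proof}[Proof of Lemma~\ref{lem:iso}]
Let $\tilde A=A+[0,1)^k$. Obtain $u$ by convolving $\mathbf 1_{\tilde A}$ with the uniform measure on $[0,v]$, once for each pair $\pm v\in\V_F$. Then $\|\partial_vu\|_1\le|A\triangle(A+v)|$. Since $\V_F$ generates $\Z^k$, we get
\[
\int\psi(\nabla u)\le P(A),\qquad\|u-\mathbf 1_{\tilde A}\|_1\le CP(A).
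\]
By the coarea formula and Markov's inequality, for each $\lambda\in(0,1)$ some level set $\mathsf E=\{u>s\}$ satisfies
\[
\int_{\partial^*\mathsf E}\psi(\nu)\le(1+\lambda)P(A),\qquad|\mathsf E\triangle\tilde A|\le CP(A)/\lambda .
\]
If $P(A)=O(|A|^{1-1/k})$, the last bound is $o(|A|)$ as $|A|\to\infty$. So \eqref{eq:wulff} gives, for all $A$,
\[
P(A)\ge(1-o(1))\,k|K_F|^{1/k}|A|^{1-1/k}\qquad\text{as }|A|\to\infty .
\]
It also shows that asymptotic equality forces $A$ to differ from a block by $o(|A|)$ sites. This proves (c) and the first bound in (a), since sets of bounded size contribute $O(1)=o(G)$.

For $|A|\le N$ we have $h|A|\le(k-1)|K_F|^{1/k}|A|^{1-1/k}$. This gives (b) for large $|A|$, and for bounded $|A|$ it holds because $h$ is small.

Finally, $W_i(z)$ is the set of sites in a convex subset of $z+sK_F$, where $s^k|K_F|=(1+o(1))i$ as $i\to\infty$. Each line $x+\Z v$ meets it in at most one run. The number of such lines that meet it is at most $(1+o(1))\int_{\partial(sK_F)}(v\cdot\nu)_+$. Summing over $v$ gives $P(W_i(z))\le(1+o(1))k|K_F|s^{k-1}$, which completes (a).
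\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transl}]
Let $S$ be the set of endpoints of the bonds between $A$ and its complement, so that $|S|\le CP(A)$. For a uniformly random unit vector $u$,
\[
\mathbb E\,\#\{(x,y)\in S^2:|u\cdot(x-y)|\le C\}\le\sum_{x,y\in S}\frac C{1+|x-y|}\le C|S|^{2-1/k}.
\]
So there is $u$ such that every slab of bounded width orthogonal to $u$ contains at most $C|S|^{1-1/(2k)}$ points of $S$.

Change $A$ into $A+e$ one site at a time, in increasing order of $u\cdot x$. An intermediate set agrees with $A+e$ below a hyperplane $\{u\cdot x=s\}$ and with $A$ above it. Outside a slab of bounded width around this hyperplane, its boundary bonds correspond injectively to boundary bonds of $A$ of the same direction: translate those below by $-e$ and keep those above. Each remaining boundary bond is within bounded distance of a point of $S$ in a slightly wider slab. The bound on $P$ follows.
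\end{proof}

\end{document}
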